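# SHACL shape containment with counting and regular paths is coNExpTime-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leinberger, Seifer, Rienstra, Lämmel and Staab decided SHACL shape containment for fragments without transitive closure. We show that containment over finite graphs is coNExpTime-complete for recursive shapes with arbitrary regular paths, constants, inverses and counting along single steps. The proof also shows that finite satisfiability is NExpTime-complete for the description logic $\mathcal{ZOIQ}$, and for two-variable logic with counting and any number of successor relations. To our knowledge, none of these three problems was known to be decidable. For the last one, the best bound without counting was 2ExpSpace.

## 1. Introduction

### 1.1 The problem

A graph is a finite set of nodes with edges labelled by properties $p$. Paths are given by

$$\rho ::= \mathrm{id}\mid p\mid \rho^-\mid \rho/\rho\mid \rho\cup\rho\mid\rho^*.$$

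A *one-step path* $\beta$ uses neither $/$ nor $*$. The language $\mathcal L^{\rm reg}$ has the constraints

$$\phi ::= \top\mid s\mid v\mid\neg\phi\mid\phi\wedge\phi\mid\exists\rho.\phi\mid{\geq_n}\beta.\phi\mid \mathrm{eq}(\beta,\beta')\mid\mathrm{disj}(\beta,\beta')\mid\mathrm{closed}(P).$$

Here $s$ is a shape name, $v$ is a constant, and $n$ is written in binary. The constraints eq and disj say that the two sets of successors are equal, respectively disjoint. The constraint $\mathrm{closed}(P)$ forbids outgoing edges with labels outside the finite set $P$.

We use the semantics of [14], including its erratum. A shape is a triple $(s,\phi,q)$. Its target $q$ is empty ($\bot$), a list of constants, the instances of a class, or the subjects or objects of a property. Recursion and negation are unrestricted.

An assignment of sets of shape names to nodes is *faithful* if, for every shape $(s,\phi,q)$:

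- $s$ is assigned exactly where $\phi$ holds;
- every target of $q$ is a node of the graph and is assigned $s$.

Shape $s$ is *contained* in $s'$ if, in every graph and every faithful assignment, each node assigned $s$ is assigned $s'$.

### 1.2 Previous results

**SHACL.** Leinberger et al. [14] omit $\cup$ and $*$, and reduce containment to finite entailment in $\mathcal{ALCOIQ}(\circ)$. Their method with standard entailment is complete when inverses and concatenation are absent. Their largest decidable fragment, $\mathcal L^{\rm restr}$, allows $\exists\rho.\phi$ and ${\geq_n}p.\phi$, and relies on finite reasoning in $\mathcal{SROIQ}$ [13].

Pareti et al. [17, 18] prove that finite satisfiability is NExpTime-complete for a fragment with counting but without $/$ and $*$. Their decidable fragments with $*$ have no counting. Oudshoorn [15] refines this classification using description logics. Oudshoorn, Ortiz and Šimkus [16] study the different problem of implication between recursive documents, without counting.

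**Description logics.** The logic combining regular paths, nominals, inverses and counting is $\mathcal{ZOIQ}$. Unrestricted satisfiability is decidable if one of the last three features is dropped [4]. Finite reasoning is decidable without counting or without inverses [2]. With all three features, Jung, Lutz and Zeume [12] obtain NExpTime and 2NExpTime bounds for two fragments that restrict the starred expressions and have functionality in place of counting.

**Two-variable logic.** Finite satisfiability of $\mathrm C^2$, two-variable logic with counting, is NExpTime-complete [19], and remains so with two forests [5, 6]. Jeż, Michaliszyn and Witkowski [11] recently handled arbitrarily many successor relations, without counting. They obtain a 2ExpSpace algorithm and a triply exponential model bound.

### 1.3 New results

**Theorem 1.** Shape containment for $\mathcal L^{\rm reg}$ is coNExpTime-complete. If containment fails, there is a counterexample of at most doubly exponential size.

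This follows from a more general theorem. Consider $\mathrm C^2$ with equality, unary and binary predicates, and numbers in binary. An array $(E_{ij})_{i,j\in[k]}$ of binary predicates defines, in a structure with domain $A$, a directed graph on $A\times[k]$:

$$(a,i)\to(b,j)\quad\text{iff}\quad E_{ij}(a,b).$$

The *forest constraint* says that this graph is acyclic and has out-degree at most one.

**Theorem 2.** It is NExpTime-complete to decide whether a $\mathrm C^2$ sentence has a finite model satisfying a given forest constraint, where $k$ is part of the input. If there is such a model, there is one of at most doubly exponential size.

**Corollary 3.** Finite satisfiability is NExpTime-complete, with a doubly exponential model bound, for:

1. $\mathcal{ZOIQ}$ knowledge bases;
2. $\mathrm C^2$ with arbitrarily many predicates, each required to be the successor relation of a linear order or the parent relation of a forest.

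Over finite models, part 1 removes the restrictions of [12]. Part 2 lowers the 2ExpSpace bound of [11] to the optimal one, removes an exponential from its model bound, and adds counting. We make no claim about infinite models. The restriction of counting to single steps cannot be dropped (Section 8.3).

**Method and credit.** We view a model as tiles glued along ports so that the wires running through them form no cycle. The central step, Lemma 11, says that after a normalisation any port can be glued to all but boundedly many ports of the opposite colour. This gives models with small cuts, and a rank bound then gives short descriptions of them.

Several ingredients adapt known ideas:

- Signed counting of marked cycles is used in [11], and the parity version resembles Cut&Count [7].
- Lemma 7 is a linear-algebraic analogue of the Eisenbrand–Shmonin bound [8].
- Section 4 uses heavy paths [20] and summaries of two-way runs [22].
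- Section 5 uses a sunflower argument [9].
- The cores, silent pairs and tags of Section 7 follow [19, 5, 11].

All upper bounds are proved from scratch. Logarithms are binary.

## 2. Gluing

A *palette of width $k$* is a finite set of $\gamma\ge2$ colours with a fixed-point-free involution $c\mapsto\bar c$. Each colour has a set $\mathrm{out}(c)\subseteq[k]$, with $\mathrm{out}(\bar c)=[k]\setminus\mathrm{out}(c)$.

A *piece* has a finite set of coloured *ports*. A port $p$ of colour $c$ has *slots* $(p,i)$ for $i\in[k]$. The slot is an *exit* if $i\in\mathrm{out}(c)$, and an *entry* otherwise. The piece also has a partial function from entries to exits, whose arcs are its *wires*. We write $X+Y$ for disjoint union.

An *edge* is a pair $e=\{p,q\}$ of ports of opposite colours. Its *crossing* $(e,i)$ is the arc between $(p,i)$ and $(q,i)$, directed from the exit to the entry. A *gluing* $H$ of $X$ is a set of disjoint edges. The wires of $X$ and the crossings of $H$ form a directed graph $X[H]$ on the slots, of out-degree at most one.

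A gluing is *complete* if it covers all ports, and *acyclic* if $X[H]$ is acyclic. A *solution* is a complete acyclic gluing. Let $Z(X)$ be the number of solutions, and call $X$ *solvable* if $Z(X)>0$.

For acyclic $H$, the piece $X/H$ consists of the uncovered, or *open*, ports. It has a wire from an entry to an exit whenever $X[H]$ has a path from the former to the latter. The solutions of $X/H+Y$ are exactly the sets $M\setminus H$ where $M\supseteq H$ solves $X+Y$.

Fix a piece $R$, the *root*, and a set of pieces called *tiles*. An *assembly* is a solution of $R+T_1+\dots+T_n$, where the $T_j$ are copies of tiles.

A *program* is a list of explicitly written lines $X=(Y_1+\dots+Y_r)/H$. Each $Y_j$ is a copy of the root, of a tile, or of a piece defined earlier, and $H$ is acyclic. The last piece must have no ports, and its full expansion must contain exactly one root. A program thus describes an assembly. Apart from membership in the set of tiles, its correctness can be checked in polynomial time.

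**Theorem 4.** There is a polynomial $f$ with the following property. Suppose the root and all tiles have at most $d$ ports, where $d\ge2$, and an assembly exists. Then there is a program of size at most $(\gamma d)^{f(k)}$ describing an assembly with at most $2^{(\gamma d)^{f(k)}}$ tiles.

Sections 3–6 prove this theorem.

## 3. Counting lemmas

Put $m=\gamma2^k$. A *marking* is a set $S$ of wires with distinct heads. It gives each port the *label*

$$\lambda_S(p)=\{i:(p,i)\text{ is an end of a wire in }S\}.$$

A complete gluing $M$ *respects* $S$ if the two ports of every edge have the same label.

The markings respected by $M$ are exactly the wire sets of unions of cycles of $X[M]$. Indeed, respecting $S$ means that each marked wire is followed, and preceded, by exactly one marked wire. The cycles are pairwise disjoint, so a gluing with $z$ cycles respects exactly $2^z$ markings.

**Lemma 5 (exchange).** Let $M$ be a solution, and let $F\subseteq M$ consist of more than $2^k$ edges with colours $\{c,\bar c\}$. Then some solution other than $M$ contains $M\setminus F$.

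*Proof.* Count the pairs $(M',S)$ where $M'\supseteq M\setminus F$ is complete and respects $S$. For fixed $S$, two $c$-ports of $F$ have the same label. Exchanging their partners is a fixed-point-free involution on the possible $M'$. So the count is even.

The count also equals $\sum_{M'}2^{\#\text{cycles}(M')}$. Hence the number of acyclic $M'$ is even, and $M$ is one of them. ∎

**Lemma 6 (rank).** As $X$ ranges over the pieces with at most $P$ ports, the functions $Y\mapsto Z(X+Y)$ span a rational vector space of dimension at most $(P+1)^m$.

*Proof.* For a marking $S$ of $X$, put

$$g_{X,S}(Y)=\sum_{T\text{ marking of }Y}\ \sum_{M\text{ respecting }S\cup T}(-1)^{\#\text{marked cycles}}.$$

A complete gluing with $z$ cycles contributes $(1-1)^z$ to $\sum_S g_{X,S}(Y)$. This sum therefore equals $Z(X+Y)$.

Suppose $(X,S)$ and $(X',S')$ have equally many ports of each colour and label. Identify their ports accordingly. Then $S$ and $S'$ are bijections between the same entries and the same exits.

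The marked cycles are the cycles of the permutation "follow a wire, then a crossing" of the marked entries. Replacing $S$ by $S'$ composes this permutation with $S^{-1}S'$, which does not depend on $Y$, $T$ or $M$. Thus $g_{X',S'}=\mathrm{sgn}(S^{-1}S')\,g_{X,S}$. Up to sign, there are at most $(P+1)^m$ functions $g_{X,S}$. ∎

**Lemma 7 (few different pieces).** Suppose $Y+X_1+\dots+X_n$ is solvable and each $X_i$ has at most $P$ ports, where $P\ge1$. Then $Y+\sum_i x_iX_i$ is solvable for some $x\in\mathbb N^n$ with sum $n$ and at most $4(m+1)^2P$ nonzero entries.

*Proof.* Take the lexicographically least $x$ with sum $n$ for which $Y+\sum x_iX_i$ is solvable. Let $s$ be the size of its support. For a subset $I$ of the support, write $X_I=\sum_{i\in I}X_i$.

Suppose $2^s>(s+1)(sP+1)^m$. By Lemma 6, the functions $Z(X_I+\cdot)$, for the sets $I$ of some one cardinality, are linearly dependent. So one of them is a linear combination of functions $Z(X_J+\cdot)$ with $|J|=|I|$ and $\mathbf 1_J<_{\rm lex}\mathbf 1_I$. Evaluate this identity at $Y+\sum_i(x-\mathbf 1_I)_iX_i$. The left side is positive, so some vector $x-\mathbf 1_I+\mathbf 1_J$ gives a solvable sum. This contradicts the choice of $x$.

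Hence $s\le(m+1)\log(sP+1)\le2(m+1)\sqrt{sP}$. ∎

## 4. Removing merges and U-turns

A piece is *plain* if its wiring is injective and no wire joins two slots of the same port.

**Lemma 8.** Let $M$ solve $X_0+\dots+X_n$ and have fewer than $2^\ell$ crossings, where $\ell\ge1$. There are plain pieces $X_j'$, with the same ports, entries and exits as $X_j$, over a palette of size at most $\gamma(\ell^2(k+2))^k$, such that:

1. $M$ solves $X'_0+\dots+X'_n$;
2. every solution of any sum of copies of the $X_j'$ solves the corresponding sum of copies of the $X_j$.

*Proof.* We perform three steps. Each adds an annotation to the colours, the same at both ports of each edge of $M$, and changes the wires. Each step has properties 1 and 2. We say that a wire goes from the crossing at its tail to the crossing at its head.

**Step 1: merges.** Annotate each crossing $v$ with $\lfloor\log n_v\rfloor$, where $n_v$ counts the crossings from which $v$ is reachable, including $v$. There are at most $\ell$ values, and they do not decrease along wires.

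Keep only the wires that preserve the value. Two immediate predecessors of $v$ are reached from disjoint sets of crossings, so they cannot both have the value of $v$. The wiring is therefore injective. In any gluing that respects the annotations, a cycle of old wires has constant value, so all its wires are kept.

**Step 2: U-turns.** The crossings of $M$ now form disjoint sequences, one for each path. Read each sequence using a stack. If the current crossing and the top of the stack cross the same edge in opposite directions, pop the top. Call the popped crossing an *opener* and the current one its *closer*. Otherwise push the current crossing. Crossings that are pushed and never popped are *survivors*.

Annotate each crossing with its role and, for an opener, the index of its closer. There are at most $k+2$ possibilities.

For an entry $s$, define $\mathrm{skip}(s)$ inside its piece as follows. Follow the wire from $s$. If it reaches the exit $(p,i)$ of an opener with closer index $i'$, continue from the entry $(p,i')$. The result is the first exit of a non-opener that is reached. It is undefined if a wire is missing. The process terminates because it advances along a path of $M$.

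The stack discipline gives three facts about each annotated piece.

- (a) From the entry of an opener, skip leads to the exit of its closer.
- (b) From the entry of a closer, skip is undefined, leads to a survivor, or leads to a closer at a different port.
- (c) From the entry of a survivor, skip is undefined or leads to a survivor at a different port.

To see that the ports differ, consider the two corresponding openers in (b), or the two survivors in (c). One was pushed directly on top of the other. If they used the same port of this piece, there would have been a pop instead.

The new wires are the arcs $s\to\mathrm{skip}(s)$ from closers to closers and from survivors to survivors. None joins a port to itself. They advance along the old paths, so $M$ stays acyclic.

For property 2, take any solution for the new wires. We claim that, under the old wires, each opener $u$ reaches its closer $v$. Use induction on $v$ in a topological order for the new wires. By (a), computing skip from $u$ passes openers $u_1,\dots,u_r$, with closers $v_1,\dots,v_r$, and ends at $v$. Each $v_j$ has a new wire to $v$. By induction $u_j$ reaches $v_j$, and so $u$ reaches $v$.

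It follows that the old path from an entry $s$ reaches $\mathrm{skip}(s)$ if this is defined, and terminates otherwise. By (c) and acyclicity of the new wiring, old paths from survivors terminate. By (b), the same then holds for closers, and by (a) for openers. So the old wiring has no cycle.

**Step 3.** Repeat Step 1. This only deletes wires, so the resulting pieces are plain. ∎

## 5. Almost every partner is possible

In a plain piece, call two ports *adjacent* if a wire joins them. Call them *far* if their distance in this adjacency graph exceeds two. Each port has at most $k$ neighbours, so it is far from all but at most $k^2$ other ports.

Suppose an edge $e$ joins far ports of a plain piece $X$. No wire joins two slots of $e$, so no walk uses crossings of $e$ twice. The two ports also have no common neighbour. Hence **$\{e\}$ is acyclic and $X/\{e\}$ is plain**.

Put $K=4k^2(2^k+1)^2$.

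**Lemma 9 (a cheap edge).** Let $M$ solve a plain piece. Let $F\subseteq M$ consist of $r\ge K$ edges with colours $\{c,\bar c\}$. Give nonnegative costs, of total at most $W$, to the pairs formed by a $c$-port and a $\bar c$-port of $F$. Then some solution containing $M\setminus F$ contains such a pair that is far and costs at most $KW/r^2$.

*Proof.* Choose $t=2^k+1$ edges of $F$ uniformly at random. A *cross pair* consists of the $c$-port of one chosen edge and the $\bar c$-port of another. Any given pair is a cross pair with probability at most $t^2/r^2$.

The expected number of cross pairs that are not far is at most $k^2t^2/r\le1/4$. The expected total cost of the cross pairs is at most $t^2W/r^2$. By Markov's inequality, for some choice all cross pairs are far and cost at most $2t^2W/r^2$. Lemma 5 gives a solution using one of them. ∎

Consider edges $e=\{p,q\}$ and $e'=\{p',q'\}$, where $p$ and $p'$ have the same colour. To *swap* them is to replace them by $\{p,q'\}$ and $\{p',q\}$. For every $i$, this exchanges the heads of the crossings $(e,i)$ and $(e',i)$.

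Put $Q=2^{(k+2)^4}$.

**Lemma 10 (detaching an edge).** Let $H$ be an acyclic gluing of a plain piece $X$. Let $B\subseteq H$ consist of at least $Q$ edges with colours $\{c,\bar c\}$, and let $I\subseteq[k]$. Suppose that for each $i\in I$, a maximal path $P_i$ of $X[H]$ contains all the crossings $(e,i)$ with $e\in B$, and no other crossing of $B$.

Then there are swaps of disjoint pairs of edges of $B$, and an unswapped edge $y\in B$, with the following effect. Each $P_i$ becomes a path with the same ends, together with one cycle, and this cycle contains $(y,i)$.

*Proof.* Each $P_i$ gives a linear order $<_i$ on $B$. An *$h$-cube* is a family of distinct edges indexed by $\{0,1\}^h$, together with *signs* $s_1,\dots,s_h\in\mathbb F_2^I$, satisfying the following. If the last coordinate in which $u$ and $v$ differ is $j$, and $u_j=0$, then

$$u<_iv\iff s_j(i)=0.$$

**Finding a cube.** Let $t=2^{k(k+1)}+1$. We show by induction that, for $h\le k+2$, any $t^{(k+1)h}$ edges contain an $h$-cube. The case $h=0$ is trivial.

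Any $t$ disjoint sets of size $tn$ in a linear order have subsets of size $n$ lying in pairwise disjoint intervals. To find them, scan from the left until one set has $n$ scanned elements. Keep those, retire that set, discard the other scanned elements, and repeat.

For the induction step, split the edges into $t$ equal sets and apply this procedure once for each order. The resulting sets are separated in every order, and each contains an $(h-1)$-cube. Since $2^{k(h-1)}<t$, two of these cubes have the same signs. Together they form an $h$-cube.

As $t^{(k+1)(k+2)}\le Q$, the set $B$ contains a $(k+2)$-cube.

**Choosing the swaps.** The $k+2$ vectors $(s_j,1)$ are linearly dependent over $\mathbb F_2$. So some nonempty set of indices, of even size, has signs summing to zero. Let $j_0$ and $j_1$ be its least and greatest elements, and let $J$ be the rest. Then $|J|$ is even and

$$s_{j_1}+\sum_{j\in J}s_j=s_{j_0}.\tag{1}$$

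Writing $\varepsilon_j$ for the unit vectors, name the edges

$$x=0,\quad y=\varepsilon_{j_0},\quad z=\varepsilon_{j_1},\qquad x_j=\varepsilon_j,\quad z_j=\varepsilon_{j_1}+\varepsilon_j\quad(j\in J).$$

Swap $x_j$ with $z_j$ for every $j\in J$.

Fix $i\in I$. Before the swaps, the sets $\{x,y\}\cup\{x_j\}$ and $\{z\}\cup\{z_j\}$ lie in disjoint intervals of $P_i$. The former comes first exactly when $s_{j_1}(i)=0$. The map $x\mapsto z$, $x_j\mapsto z_j$ preserves the order.

Let $U_1,\dots,U_{|J|-1}$ be the segments of $P_i$ between consecutive $x_j$. Define $V_1,\dots,V_{|J|-1}$ likewise for the $z_j$. Since $|J|$ is even, the swaps exchange $U_r$ with $V_r$ for odd $r$, and leave the rest of the path in place.

An edge $x_j$ precedes $x$ exactly when it precedes $y$, namely when $s_j(i)=1$. So $x$ and $y$ stay together, and they change sides with $z$ exactly when $\sum_{j\in J}s_j(i)=1$. By (1), after the swaps they precede $z$ exactly when $s_{j_0}(i)=0$, that is, exactly when $x$ precedes $y$.

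Thus $y$ now lies between $x$ and $z$ on every path. Swapping $x$ with $z$ detaches the required cycles. ∎

Define

$$L=4k^2K\gamma^2,\qquad Q'=Q+2k(L+1),\qquad a=2Q'(k^2Q')^k,\qquad N=2a.$$

Note that $N\le\gamma^{\mathrm{poly}(k)}$.

**Lemma 11 (free choice).** Let $X$ be plain and solvable. Let $w$ be a port of colour $\bar c$, and let $U$ be a set of at least $N$ ports of colour $c$. Then some solution joins $w$ to a port of $U$.

*Proof.* Take a solution $M$, and let $e_w$ be its edge at $w$. We may assume that $e_w$ misses $U$.

**Step 1: fixing almost all edges.** We modify $M$ while growing sets $A\subseteq H\subseteq M\setminus\{e_w\}$, initially empty, and keeping $X/H$ plain. The graph $X[H]$ is a disjoint union of maximal paths, which we call *$H$-paths*. An edge of $A$ is *spoiled* if two of its crossings lie on the same $H$-path.

The cost of a pair $p,q$ of open ports is the number of edges $e\in A$ such that both $p$ and $q$ have a slot on some $H$-path through $e$. Slots of open ports occur only at the ends of $H$-paths, so the paths through $e$ meet at most $2k$ open ports. For any fixed pair of opposite colours, the total cost is therefore at most $k^2|A|$.

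A *move* applies Lemma 9 to $X/H$ and a set $F\subseteq M\setminus(H\cup\{e_w\})$. It updates $M$ and adds the resulting far edge to $H$. Since the edge is far, each new $H$-path joins just two old ones, one meeting each of its ports. So the crossings of the new edge lie on different $H$-paths, and the number of newly spoiled edges is at most its cost.

First make $a$ moves in which $F$ consists of the edges of $M\setminus H$ that meet $U$. Put each new edge into $A$ as well. Throughout, $|F|\ge a\ge K$. These moves spoil at most $a\cdot Kk^2a/a^2=Kk^2\le a/4$ edges.

Then leave $A$ fixed. While $M\setminus(H\cup\{e_w\})$ has $u>L$ edges, make a move on its edges with the most frequent pair of colours. Here $|F|\ge u/\gamma\ge K$. These moves spoil at most

$$\sum_{u>L}\frac{Kk^2a\gamma^2}{u^2}\le \frac a4$$

edges.

At the end there are at most $2(L+1)$ open ports. At least $a/2$ edges of $A$ are unspoiled, and each has a port in $U$.

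**Step 2: a sunflower.** For an unspoiled edge $e\in A$, let $P_i(e)$ be the $H$-path through $(e,i)$. These $k$ paths are distinct.

Choose a maximal $I\subseteq[k]$ for which there is a set $B_0$ of at least $Q'(k^2Q')^{k-|I|}$ unspoiled edges on which $P_i(\cdot)$ is constant for every $i\in I$. The empty set qualifies, so such an $I$ exists.

By maximality, for $j\notin I$ any given path equals $P_j(e)$ for fewer than $|B_0|/(k^2Q')$ edges $e\in B_0$. We can therefore greedily choose $Q'$ edges of $B_0$ for which all the paths $P_j(e)$, $j\notin I$, are pairwise distinct. If $I=[k]$, take any $Q'$ edges. Call the paths with $j\notin I$ *private*.

At most $2k(L+1)$ paths meet open ports. Discard each chosen edge that has such a private path. This leaves a set $B$ of at least $Q$ edges. Each remaining private path is a whole component of $X[M]$, contains exactly one crossing of $B$, and avoids $e_w$. The constant paths satisfy the hypothesis of Lemma 10, because the edges of $B$ are unspoiled.

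**Step 3: splicing.** Perform the swaps of Lemma 10 in $M$. Private paths merely exchange their final segments, and those of $y$ are untouched. The constant paths keep their ends. So the only cycles are the detached ones, one through $(y,i)$ for each $i\in I$. They contain no other crossing of $y$ or $e_w$.

Now swap $y$ with $e_w$.

- For $i\in I$, this opens the detached cycle and inserts it into the crossing $(e_w,i)$. The effect is to subdivide that arc.
- For $i\notin I$, one new crossing leads into the final segment of a private path. The other is reached only from the initial segment of that path. Neither lies on a cycle.

The result is a solution. It joins $w$ to the $c$-port of $y$, which lies in $U$. ∎

The *imbalance* of a piece is the largest difference between its numbers of ports of colours $c$ and $\bar c$, over all $c$. Gluing does not change it.

**Lemma 12 (small boundary).** Let $X+Y$ be plain and solvable, and let $X$ have imbalance at most $\delta$. Then $X$ has an acyclic gluing $H$ such that $X/H$ is plain, $X/H+Y$ is solvable, and $X/H$ has at most $\gamma(N+k^2+\delta)$ ports.

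*Proof.* If $X$ has more ports than this, some colour $c$ occurs more than $N+k^2+\delta$ times. Then $X$ has a port $w$ of colour $\bar c$, and at least $N$ ports of colour $c$ that are far from $w$. By Lemma 11, some solution of $X+Y$ joins $w$ to one of them. Glue that pair and repeat. ∎

## 6. Proof of Theorem 4

Take an assembly with the least possible number $n$ of tiles. The case $n=0$ is trivial. Put $\ell=\lceil\log(kd(n+1))\rceil$. Call a quantity *small* if it is at most $(\gamma d\ell)^{\mathrm{poly}(k)}$, for an absolute polynomial.

Apply Lemma 8, and use primes for the plain pieces and for the parameters of their palette. The numbers $\gamma'$, $m'$ and $N'$ are small. By Lemma 7 there is a solvable sum

$$R'+\sum_{j=1}^t x_jT_j',\qquad x_j\ge1,\quad\sum_jx_j=n,$$

with $t$ small. Write $yT'$ for $\sum_jy_jT'_j$.

The displayed sum has imbalance zero. Suppose $|y_j-\theta x_j|\le1$ for all $j$ and some $\theta\in[0,1]$. Then, by linearity, both $yT'$ and $R'+yT'$ have imbalance at most $\delta=(t+1)d$. Put

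$$\omega=\gamma'(N'+k^2+\delta),$$

which is small.

**Bounding $n$.** Give the $i$-th copy of $T'_j$ the time $i/x_j$, and list the $n$ tiles in order of time. Every prefix, together with $R'$, has imbalance at most $\delta$. Starting from $R'$, add the tiles one at a time, and apply Lemma 12 after each addition.

Perform the same gluings on the original pieces. By Lemma 8(2), they are acyclic and give pieces $B_0=R,B_1,\dots,B_n$ over the *original* palette, each with at most $\omega$ ports. Moreover $Z(B_j+Y_j)>0$, where $Y_j$ is the sum of the original tiles after position $j$.

For $i<j$ we have $Z(B_i+Y_j)=0$, since a solution would give an assembly with fewer than $n$ tiles. So the matrix $(Z(B_i+Y_j))_{i,j}$ is triangular with nonzero diagonal. Lemma 6 gives

$$n+1\le(\omega+1)^m .$$

The exponent $m=\gamma2^k$ does not depend on $\ell$. Taking logarithms,

$$\ell\le m\cdot\mathrm{poly}(k)\cdot\log(\gamma d)\cdot(1+\log\ell).$$

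Since $1+\log\ell\le3\sqrt\ell$, we get $\ell\le(\gamma d)^{\mathrm{poly}(k)}$. This bounds $n$ as required. It also shows that every small quantity is at most $(\gamma d)^{\mathrm{poly}(k)}$.

**Building the program.** Let $x^{(h)}=\lfloor x/2^h\rfloor$, taken coordinatewise. For $h=\ell,\ell-1,\dots,0$, we construct a list of $2^h$ plain pieces such that:

- each piece is obtained by gluing $x^{(h)}T'$ and has at most $\omega$ ports;
- the list consists of copies of at most $4(m'+1)^2\omega$ pieces;
- the sum of the list with $R'+(x-2^hx^{(h)})T'$ is solvable.

For $h=\ell$, take empty pieces.

To pass from $h+1$ to $h$, pair up the pieces in the list. To each pair add the unused tiles $(x^{(h)}-2x^{(h+1)})T'$, of which there are at most $t$. Each group has the imbalance of $x^{(h)}T'$, which is at most $\delta$. Apply Lemma 12 to the groups in turn. Then apply Lemma 7 to the resulting $2^h$ pieces. This restores all three conditions.

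Write one line for each piece retained at each stage. A last line glues the piece of stage $0$ to $R'$. There are few lines and each is short, so the total size is small.

Delete the lines on which the last line does not depend. By Lemma 8(2), the expanded gluing also solves the sum of the original pieces. So every remaining line is acyclic for the original wiring, and the same instructions form the required program. ∎

## 7. Proof of Theorem 2

The lower bound holds already for $\mathrm C^2$ [19]. We prove the upper bounds. "Exponential" refers to the length of the input.

### 7.1 Normal form

Express all quantifiers by $\exists^{\ge n}$ with $n\ge1$. Working from the inside out, replace each subformula $\exists^{\ge n}y\,\psi(x,y)$ by a fresh atom $P(x)$, and symmetrically when the variables are exchanged. Using fresh binary predicates $f,g$, add

$$\forall x\forall y\,\big[(f(x,y)\to\psi)\wedge(\neg P(x)\wedge\psi\to g(x,y))\big]$$

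and the *counting conjuncts*

$$\forall x\,\exists^{\le n}y\,f(x,y),\qquad\forall x\,\exists^{\le n-1}y\,g(x,y),\qquad\forall x\,\big(P(x)\to\exists^{\ge n}y\,f(x,y)\big).$$

The result consists of counting conjuncts and one conjunct $\forall x\forall y\,\alpha$ with $\alpha$ quantifier-free. The reducts of its models are exactly the models of the input sentence.

Call all the predicates $f$, $g$ and $E_{ij}$ *bounded*. An element $a$ *points to* $b\ne a$ if some bounded predicate holds of $(a,b)$. In a model, each element points to at most $D$ others, where $D\ge1$ is an exponential bound. A pair of distinct elements is *silent* if neither points to the other.

A *1-type* is the atomic diagram of one element, and a *2-type* is that of an ordered pair of distinct elements. A 2-type is *admissible* if it satisfies $\forall x\forall y\,\alpha$. We call $(a,1),\dots,(a,k)$ the *nodes* of $a$.

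### 7.2 Bounding degrees

Take a finite model. Form a *core* $\Omega$ by choosing $2D+2$ elements of each 1-type, or all of them if there are fewer.

Any two 1-types realised outside $\Omega$, equal or not, extend to an admissible silent 2-type. Indeed, their representatives in $\Omega$ form more unordered pairs than they have pointers.

A node is *live* if it is reachable from a node of the core, possibly in zero steps. A pair $(a,b)$ of distinct elements is *live* if an arc goes from a live node of $a$ to a node of $b$. The live nodes lie on $k|\Omega|$ simple paths. So for each $b$, at most $k^2|\Omega|$ pairs $(a,b)$ are live.

Suppose that $a,b\notin\Omega$ satisfy the following:

- $a$ points to $b$;
- neither $b$ nor any core element points to $a$;
- $(a,b)$ is not live.

Choose $r\in\Omega$ with the 1-type of $b$ such that $a$ does not point to $r$. The pair $(a,r)$ is silent. Exchange the 2-types of $(a,b)$ and $(a,r)$.

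This preserves $\alpha$, the counting conjuncts and all out-degrees. No arc leaving a live node changes, so the live nodes stay the same. Each new arc goes from a non-live node to a core node, and hence lies on no cycle. We therefore still have a model, with fewer non-silent pairs outside $\Omega$. Repeat until no such $a,b$ remain.

Call $\{a,b\}$ a *link* in either of two cases:

- $a,b\notin\Omega$, and the pair is not silent;
- $a\notin\Omega$, $b\in\Omega$, and either $b$ points to $a$ or $(a,b)$ is live.

Every element now lies in at most $d=D+|\Omega|(1+D+k^2)$ links.

Give each element a *tag*. Core elements are their own tags. The others receive tags in $[d^2+1]$, chosen greedily so that distinct elements within distance two in the link graph have different tags.

Finally, record the live nodes in fresh unary predicates $\mathrm{Live}_i$. Add to $\alpha$ the clauses $\mathrm{Live}_i(x)\wedge E_{ij}(x,y)\to\mathrm{Live}_j(y)$. Silent pairs carry no arcs, so the statement about silent 2-types remains true.

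### 7.3 Tiles

A colour is a triple $(\tau,\tau',\theta)$ of two different tags and an admissible 2-type. Its opposite exchanges the tags and reverses $\theta$. The width is $2k$. Fix an order on the tags. The exits are the first $k$ slots if $\tau<\tau'$, and the last $k$ otherwise. Thus an edge connects the $j$-th exit of either port to the $j$-th entry of the other.

A *root description* is a nonempty structure $\Omega$ with a set of ports. The structure satisfies $\forall x\forall y\,\alpha$, and every $\mathrm{Live}_i$ holds everywhere in it. Each port has a colour $(r,\tau',\theta)$ with $r\in\Omega$ and $\tau'\notin\Omega$, and is *owned* by $r$. The root's own elements are those of $\Omega$.

A *tile description* is an extension of $\Omega$ by one element $a$, satisfying $\forall x\forall y\,\alpha$, together with a tag $\tau\notin\Omega$ and a set of ports. The tile's only own element is $a$, which owns all its ports. The ports have colours $(\tau,\tau',\theta)$ with pairwise different $\tau'$. For each $r\in\Omega$ we require:

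- **(T1)** If there is a port with $\tau'=r$, its $\theta$ is the 2-type of $(a,r)$.
- **(T2)** Otherwise $r$ does not point to $a$, and $\mathrm{Live}_i(a)\wedge E_{ij}(a,r)$ fails for all $i,j$.

Both kinds of description must also satisfy:

- **(D1)** The first 1-type in each port's $\theta$ is that of its owner.
- **(D2)** Each own element satisfies the counting conjuncts, and its nodes have out-degree at most one. Here we count the elements of the described structure, plus one further neighbour of 2-type $\theta$ for each port with $\tau'\notin\Omega$ that the element owns.
- **(D3)** There is no cycle among the nodes of the own elements.

A description defines a piece as follows. For the $j$-th entry of a port owned by $u$, start at the node $(u,j)$. Follow arcs among nodes of own elements as long as possible, reaching a node $(u',i)$. If $u'$ owns a port whose 2-type contains $E_{ij'}(x,y)$, wire the entry to the $j'$-th exit of that port. Otherwise the entry has no wire. By (D2) and (D3), this is well defined.

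**From a model to an assembly.** The model of Section 7.2 gives a root, and one tile for each element outside $\Omega$, with one port for each end of a link. The links form a complete gluing. It is acyclic, because a cycle of slots would give a cycle of nodes. The tiles also satisfy:

- **(S)** Any two 1-types of own elements of tiles, equal or not, extend to an admissible silent 2-type.

**From an assembly to a model.** Take any assembly of described pieces satisfying (S). The domain consists of $\Omega$ and one element for each copy of a tile.

Pairs that meet $\Omega$ get their 2-types from the descriptions. Two tile elements joined by an edge get the 2-type in its colour. All remaining pairs get silent 2-types from (S). The conditions on tags exclude loops and multiple edges between elements, so the structure is well defined. It satisfies $\forall x\forall y\,\alpha$.

By (T1) and (T2), the pointers from a core element to tile elements are exactly those recorded at its ports. So (D2) gives the counting conjuncts and the out-degree bound for every element.

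Suppose there is a cycle of nodes. By (T2), an arc between different pieces that does not run along an edge goes from a node $(a,i)$ with $\neg\mathrm{Live}_i(a)$ into the core. But the predicates $\mathrm{Live}_i$ hold on the core and propagate along arcs, so the cycle contains no such arc. By (D3) it does not stay within one piece. It therefore gives a cycle of wires and crossings, which is impossible.

### 7.4 The algorithm

The core, the palette and $d$ have exponential size, and the width is $2k$. By Theorem 4, a satisfiable input has a program of exponential size, built from the root and tiles of its model.

Guess such a program, together with descriptions of its root and tiles. Check the descriptions, condition (S), and the program. This takes exponential time, and by Section 7.3 acceptance implies that a finite model exists.

The assembly given by Theorem 4 has at most doubly exponentially many tiles, which proves the model bound. ∎

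## 8. Consequences

### 8.1 Upper bound in Theorem 1

We reduce non-containment to Theorem 2 in polynomial time.

Use one binary predicate for each property mentioned, including `type`, and one more standing for all other properties. Represent the constants $v$ by pairwise disjoint unary predicates $O_v$, each with at most one element. Require $O_v$ to be nonempty when $v$ is listed as a target. Use a unary predicate $A_\phi$ for each shape name and each subconstraint $\phi$.

One-step paths are quantifier-free formulas in $x,y$. So $\mathrm C^2$ directly expresses:

- faithfulness;
- the existence of a node assigned $s$ but not $s'$;
- the meaning of every constructor other than $\exists\rho.\phi$;
- the absence of isolated nodes, if that convention is wanted.

For each $\exists\rho.\phi$, take a nondeterministic automaton for $\rho$ of polynomial size. Its transitions are labelled by the formulas $p(x,y)$, $p(y,x)$ and $x=y$. Let $\chi_{ij}(x,y)$ be the disjunction of the labels from state $i$ to state $j$. Let $F_i(x)$ be $A_\phi(x)$ if $i$ is final, and false otherwise.

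Give the automata disjoint state sets with union $[k]$, adding a dummy state if there are none. Make $E_{ij}$ empty unless $i$ and $j$ belong to the same automaton. With fresh unary predicates $G_i$, add the universal closures of

$$F_i(x)\to G_i(x),\qquad \chi_{ij}(x,y)\wedge G_j(y)\to G_i(x),$$

$$G_i(x)\to F_i(x)\vee\exists y\bigvee_jE_{ij}(x,y),\qquad E_{ij}(x,y)\to\chi_{ij}(x,y)\wedge G_j(y).$$

Also add $\forall x\,(A_{\exists\rho.\phi}(x)\leftrightarrow G_{i_0}(x))$, where $i_0$ is the initial state.

The first line forces $G_i(a)$ whenever a run from $(a,i)$ reaches a final state at an element satisfying $A_\phi$. Conversely, suppose $G_i(a)$ holds. The second line lets us follow arcs of the forest until such a configuration is reached, and finiteness and acyclicity guarantee that it is. So every model gives a counterexample: name the element of $O_v$ by $v$, and give the other elements fresh names.

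In the other direction, take a counterexample. Interpret $G_i$ by the existence of such a run. At each configuration where $G_i$ holds and $F_i$ fails, let the forest arc be the first step of a shortest such run. Distances decrease along arcs, so the forest constraint holds.

Both translations preserve the domain, so the size bound transfers too.

### 8.2 Lower bound and Corollary 3

The shape $(s,s,\bot)$ provides an unconstrained node label. The shape $(s,\neg s\wedge\neg\phi,\bot)$ forces $\phi$ to hold at every node. A set of such requirements has a nonempty finite model exactly when a shape with constraint $\top$ is not contained in one with constraint $\neg\top$.

Following the approach of Tobies [21], we encode the tiling of the $2^n\times2^n$ torus with a prescribed initial segment. This problem is NExpTime-hard [3]. Label each node with a level in $\{0,\dots,2n\}$ and with $2n$ bits, and require the following.

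- Only the constant $v$ can have level $0$.
- A node of level $j<2n$ has exactly two $p$-successors. Both have level $j+1$ and share its first $j$ bits, and they differ in bit $j+1$.
- A node of level $j>0$ has a $p$-predecessor of level $j-1$.

By induction, a nonempty model has exactly one node of level $j$ for each prefix of $j$ bits. So the nodes of level $2n$ are the cells of the torus.

Give each cell a tile. Using two further properties, require it to have horizontal and vertical successors. Require all of these to be cells with correctly incremented coordinates and compatible tiles. These conditions and the initial segment have polynomial size. This completes the proof of Theorem 1, with hardness already for $\mathcal L^{\rm restr}$. ∎

*Proof of Corollary 3.* In $\mathcal{ZOIQ}$ [4], counting, Self and role inclusions apply to Boolean combinations of role names and their inverses. These constructs, together with nominals, concept inclusions and assertions, are expressible in $\mathrm C^2$. Regular roles are handled as in Section 8.1. The transition labels now include Boolean combinations of roles and tests $x=y\wedge A_C(x)$. The tiling reduction above gives hardness.

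For part 2, put the designated predicates on the diagonal of the array $(E_{ij})$ and make the other entries empty. The forest constraint then says that each designated predicate is the child-to-parent relation of a forest. For a successor relation, say in addition that it is injective and that exactly one element has no successor. Hardness is inherited from $\mathrm C^2$. ∎

### 8.3 Counting along two steps is undecidable

The full language of [14] allows counting over concatenations. The standard grid argument (compare [1, 17]) shows that containment is then undecidable. We include it to mark the limit of Theorem 1.

Label each node with a Wang tile and an element $(i,j)$ of $\mathbb Z_3^2$. Require a node $a$ with label $(i,j)$ to have:

- exactly one $p$-successor $h(a)$ labelled $(i+1,j)$, with a horizontally compatible tile;
- exactly one $p$-successor $u(a)$ labelled $(i,j+1)$, with a vertically compatible tile;
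- at most one $p/p$-successor labelled $(i+1,j+1)$.

Then $hu=uh$. In a finite graph there is $q\ge1$ with $h^{2q}=h^q$ and $u^{2q}=u^q$. So for any node $a$, the map $(i,j)\mapsto h^{q+i}u^{q+j}(a)$ gives a tiling of the $q\times q$ torus. Conversely, any tiled torus, repeated three times in each direction, gives a model. The existence of a tiled torus is undecidable [10].
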